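\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The gap in rough elastic contact]{The distribution of the gap between an elastic half-space and a self-affine random surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elastic half-space is pressed with nominal pressure $p$ against a rigid self-affine Gaussian surface of Hurst exponent $H$. The distribution of the gap between the two solids is a basic unknown of contact mechanics, so far studied by closure approximations and simulation. We solve the problem exactly for $H=1/2$: the gap is exponentially distributed, with an explicit mean proportional to $1/p$. For every $H\in(0,1)$ we prove that the density of small gaps $\delta$ is comparable to $p\,\delta^{(1-2H)/H}$ and that large gaps have a Weibull tail of index $2-2H$. We also prove Persson's law $|k|^{-(1+H)}$ for the spectrum of the contact pressure, in integrated form and up to constants. The exact solution is a nonlocal case of Parisi--Sourlas dimensional reduction, which we derive from a commutator identity and Gaussian integration by parts.
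\end{abstract}

\maketitle

\section{Introduction}

When an elastic block is pressed on a hard rough substrate (a rubber seal on a metal seat, for instance), the two solids touch only on a small set. Let $h(x)$, $x\in\R^2$, be the height of the substrate, $u(x)$ the height of the deformed elastic surface, and $g=u-h$ the gap. In linear elasticity without friction, the contact pressure is
\[
\mu=p+\frac{E^*}{2}\Lambda u,\qquad \Lambda=(-\Delta)^{1/2},
\]
where $p$ is the nominal pressure and $E^*$ is the contact modulus. The solids cannot overlap, they do not attract each other, and they exchange force only where they touch:
\begin{gather}\label{eq:signorini}
g\ge0,\qquad \mu\ge0,\qquad g\mu=0 .
\end{gather}
Measured surfaces are rough over many scales, and the standard model for $h$ is an isotropic Gaussian field with
\begin{gather}\label{eq:variogram}
\E(h(x)-h(y))^2=\ell^{2-2H}|x-y|^{2H},\qquad 0<H<1,
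\end{gather}
where $\ell$ is a length. The problem is to find the law of the gap, which governs leakage, lubrication and heat transfer at the interface, together with the statistics of the pressure. It is difficult because \eqref{eq:signorini} is nonlinear and nonlocal, so that all scales of the roughness interact.

The first theories replaced the surface by independent asperities \cite{gw66}. In \cite{persson01}, Persson proposed to add the roughness one scale at a time and to describe the pressure by a diffusion in the magnification $\zeta$. This gives formulas for the mean gap \cite{persson07} and for its distribution \cite{acpp11}. In this theory the area in apparent contact is of order $p\zeta^{H-1}$, and the gaps that open at magnification $\zeta$ are of order $\zeta^{-H}$. For small $\delta$ one is thus led to
\begin{gather}\label{eq:pred1}
\PP(g\le\delta)\asymp p\,\delta^{(1-H)/H}.
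\end{gather}
The theory also predicts that the spectral density of the pressure decays like
\begin{gather}\label{eq:pred2}
p\,|k|^{-(1+H)}
\end{gather}
\cite{persson08}. Simulations support this exponent against the value $2(1+H)$ of asperity models \cite{cmr08}. These derivations are not proofs. They assume, for example, that a point which has left contact never returns to it, and this fails in simulations \cite{dpm14}.

A second closure, due to Joe, Barber and their coauthors \cite{jsb17,jwb23}, lets the gap diffuse instead of the pressure. M\"user \cite{muser26} has confirmed that it reproduces simulated gap distributions very accurately. Ciavarella \cite{ciavarella26a,ciavarella26b} transformed it into a Burgers equation and solved it in closed form for $H=1/2$. In the limit of infinite bandwidth his solution \cite[Eq.~(4)]{ciavarella26b} becomes
\begin{gather}\label{eq:pred3}
\PP(g>\delta)=e^{-p\delta/T},\qquad T=\frac{E^*\ell}{4}.
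\end{gather}
As he points out, the Burgers equation is exact for a hierarchical solid but is an approximation for the half-space. To our knowledge, none of \eqref{eq:pred1}--\eqref{eq:pred3} has been proved for the elastic problem itself.

\smallskip

In this work we prove all three for the scale-free surface \eqref{eq:variogram}. Theorem~\ref{thm:exact} shows that \eqref{eq:pred3} holds exactly, at every load. Although the problem has no thermal noise, the gap follows a Boltzmann law whose temperature $T$ is set by the roughness. Theorem~\ref{thm:gap} proves \eqref{eq:pred1} for every $H$, also at the level of densities, and finds the tail of large gaps. In particular, $H=1/2$ is the only exponent for which the gap is exponential. Theorem~\ref{thm:pressure} proves \eqref{eq:pred2} after integration over $|k|\le q$. Theorems~\ref{thm:gap} and \ref{thm:pressure} give matching upper and lower bounds without logarithmic losses, but they do not identify the constants.

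The exact solution is a case of the dimensional reduction discovered by Parisi and Sourlas \cite{ps79}. For the Laplacian with white noise, rigorous versions were obtained by supersymmetric methods in \cite{klp84,adg20}. It is known at a formal level that the supersymmetry persists for long-range operators if the noise has matching long-range correlations \cite{btts13}. Our observation is that a half-space and a surface with $H=1/2$ satisfy this matching condition. We give a direct proof, which uses no anticommuting variables and extends to the constraint \eqref{eq:signorini}. For general $H$, we extract the exponent from the fact that the mean pressure is known. Arguments of this kind go back to Sinai \cite{sinai92} and Molchan \cite{molchan99} for one-dimensional persistence problems. For the deterministic obstacle problem for $\Lambda$, see \cite{silvestre07}.

Section~\ref{sec:model} fixes the model and the notation. Section~\ref{sec:exist} states the existence and uniqueness of the gap, which are proved in the appendix. In Section~\ref{sec:basic} we collect the scaling and smoothing properties of the solution. Section~\ref{sec:law} contains the main results, first for $H=1/2$ and then for general $H$.

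\section{The contact model}\label{sec:model}

From now on lengths are measured in units of $\ell$ and pressures in units of $E^*/2$, so that $T=1/2$ in \eqref{eq:pred3}. We write $\hat\varphi(k)=\int e^{-ik\cdot x}\varphi(x)\,dx$ and
\[
\kappa=\frac{1-H}{H}.
\]

\subsection{Self-affine surfaces}

The surface $h$ is the continuous centered Gaussian field on $\R^2$ with $h(0)=0$ and $\E(h(x)-h(y))^2=|x-y|^{2H}$. Equivalently,
\begin{gather}\label{eq:cov}
\E\, h(x)h(y)=c_H\int_{\R^2}(e^{ik\cdot x}-1)(e^{-ik\cdot y}-1)\,|k|^{-2-2H}\,dk .
\end{gather}
We call $c_H|k|^{-2-2H}$ the spectral density of $h$. Since $\int(1-\cos k\cdot x)|k|^{-3}dk=2\pi|x|$, we have $c_{1/2}=1/(4\pi)$. The fields $h(\cdot+z)-h(z)$ and $\lambda^{-H}h(\lambda\,\cdot)$ have the same law as $h$.

Let $\gamma=(1+H)/2$ and $w(x)=(1+|x|^2)^{\gamma/2}$. We work in the separable Banach space
\[
\X=\{f\in C(\R^2): f/w\to0\text{ at infinity}\},\qquad \|f\|=\sup|f|/w,
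\]
on which translations act continuously. Because $\E\sup_{|x|\le R}|h|=CR^H$, the Borel--Cantelli lemma gives $h\in\X$ almost surely. Fernique's theorem then gives
\begin{gather}\label{eq:fernique}
\PP(\|h\|>y)\le Ce^{-cy^2}.
\end{gather}

We shall use three more standard facts about Gaussian measures \cite{bogachev98}.
\begin{enumerate}
\item[(G1)] (Cameron--Martin.) Let $Y$ belong to the closed linear span of the variables $h(y)$, and put $\varphi(y)=\E[h(y)Y]$. Then $\E[\Psi(h)e^{Y}]=e^{\E Y^2/2}\,\E\Psi(h+\varphi)$ for measurable $\Psi\ge0$.
\item[(G2)] (Borell.) The law of $h$ is log-concave. In particular, $\delta\mapsto\PP(\Psi(h)\le\delta)$ is log-concave if $\Psi$ is continuous and convex on $\X$.
\item[(G3)] A Lipschitz function of $h\in\X$ belongs to the Malliavin--Sobolev space $\mathbb D^{1,2}$. Its Malliavin derivative is given by its directional derivatives along the shifts in (G1).
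\end{enumerate}

\subsection{The half-space operator}

For smooth $\varphi$,
\[
\Lambda\varphi(x)=\frac1{4\pi}\int_{\R^2}\frac{2\varphi(x)-\varphi(x+y)-\varphi(x-y)}{|y|^3}\,dy .
\]
Splitting the integral at $|y|=1$ shows that
\begin{gather}\label{eq:barrier}
|\Lambda w|\le C_0,
\end{gather}
and the same holds with any other exponent in $(0,1)$ in place of $\gamma$. It also shows that
\begin{gather}\label{eq:decay}
|\varphi|+|\nabla^2\varphi|\le(1+|x|)^{-3}\quad\Longrightarrow\quad|\Lambda\varphi|\le C(1+|x|)^{-3}.
\end{gather}
Hence $\Lambda v$ is a well-defined distribution for every continuous $v=O(w)$. Equations and inequalities involving $\Lambda v$ are understood in this sense.

\begin{lemma}\label{lmm:max}
Let $v=O(w)$ be continuous and let $\eta>0$. If $\Lambda v\le-\eta$ on the open set $\{v>0\}$, then $v\le0$.
\end{lemma}

\begin{proof}
Let $\tilde w=(1+|x|^2)^{\tilde\gamma/2}$ with $\gamma<\tilde\gamma<1$. If $v$ is positive somewhere, choose $\e>0$ such that $\sup(v-\e\tilde w)>0$ and $\e\|\Lambda\tilde w\|_\infty<\eta$. Let $v_n$ be standard mollifications of $v$. The function $v_n-\e\tilde w$ attains its maximum at some point $x_n$, and for large $n$ these points lie in a fixed compact subset of $\{v>0\}$. For large $n$ we therefore get $0\le\Lambda(v_n-\e\tilde w)(x_n)\le-\eta+\e\|\Lambda\tilde w\|_\infty<0$, a contradiction.
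\end{proof}

The semigroup $e^{-t\Lambda}$ and the resolvent $(\Lambda+m)^{-1}$ are the convolutions with
\[
P_t(x)=\frac{t}{2\pi(t^2+|x|^2)^{3/2}},\qquad R_m(x)=\int_0^\infty e^{-mt}P_t(x)\,dt .
\]
We use the same letters for the kernels and the operators. Direct computation gives
\begin{gather}\label{eq:kernels}
|\Lambda P_t|=|\partial_tP_t|\le\frac2tP_t,\qquad R_m(x)\le\frac1{2\pi}\min\Big(\frac1{|x|},\frac1{m^2|x|^3}\Big).
\end{gather}

\section{Existence of the equilibrium gap}\label{sec:exist}

The surface is nowhere differentiable, so the pressure has to be treated as a measure.

\begin{definition}\label{def:gap}
Let $p>0$ and $h\in\X$. An equilibrium gap is a nonnegative function $g\in\X$ such that
\[
\mu=p+\Lambda(g+h)
\]
is a nonnegative measure with $\mu(\{g>0\})=0$. We write $u=g+h$.
\end{definition}

We also consider soft interactions. We call $b\in C^2(\R)$ a \emph{regular law} if $b''$ is bounded and $0<m\le b'\le M$ for some constants $m,M$. The corresponding equilibrium equation is
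\begin{gather}\label{eq:soft}
\Lambda(g+h)+b(g)=0 .
\end{gather}
Here $b$ is the load minus the repulsion between the surfaces. To approximate the hard wall, fix a convex $\beta\in C^2(\R)$ that vanishes on $[0,\infty)$ and has $\beta''>0$ exactly on $(-1,0)$. Then
\begin{gather}\label{eq:bn}
b_n(y)=p+\frac yn-n\beta(y),\qquad n\ge1,
\end{gather}
are concave regular laws. The following theorem is deterministic. Its proof is a penalization argument, given in the appendix.

\begin{theorem}\label{thm:exist}
Let $p>0$ and $h\in\X$.

\textup{(a)} There is a unique equilibrium gap $g[h]$, and $h\mapsto g[h]$ is continuous on $\X$. The function $u[h]=g[h]+h$ is the least continuous $v=O(w)$ with $v\ge h$ and $\Lambda v+p\ge0$.

\textup{(b)} For a regular law $b$, Equation \eqref{eq:soft} has a unique solution $g_b[h]\in\X$. The map $h\mapsto g_b[h]$ is Lipschitz on $\X$, and $|g_b[h+\varphi]-g_b[h]|\le2\|\varphi\|_\infty$ for bounded continuous $\varphi$.

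\textup{(c)} $g_{b_n}[h]\to g[h]$ locally uniformly.
\end{theorem}

\section{Some basic properties of the gap}\label{sec:basic}

The minimality in Theorem~\ref{thm:exist}(a) has three immediate consequences. First, $h\mapsto g[h](x)$ is convex. Second, for bounded continuous $\varphi$,
\begin{gather}\label{eq:supnorm}
|u[h+\varphi]-u[h]|\le\|\varphi\|_\infty,\qquad|g[h+\varphi]-g[h]|\le2\|\varphi\|_\infty .
\end{gather}
Third, using $u[h]+\varphi$ as a competitor,
\begin{gather}\label{eq:mono}
g[h+\varphi]\le g[h]\qquad\text{if }\varphi\in\X\text{ and }\Lambda\varphi\ge0 .
\end{gather}

Now let $h$ be the random surface. By uniqueness, $g$ and $g_b$ commute with translations and do not change when a constant is added to $h$. Hence $g$, $g_b$ and $\mu$ are stationary, jointly with the increments of $h$. Uniqueness also gives the scaling symmetry
\begin{gather}\label{eq:scaling}
(h,g,\mu,p)\longmapsto\big(\lambda^{-H}h(\lambda\,\cdot),\ \lambda^{-H}g(\lambda\,\cdot),\ \lambda^{1-H}\mu(\lambda\,\cdot),\ \lambda^{1-H}p\big),
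\end{gather}
where $\mu$ is rescaled as a distribution. Taking $\lambda=\delta^{1/H}$ shows that $\PP(g(0)\le\delta)$ depends only on $p\delta^\kappa$.

\begin{lemma}\label{lmm:tail}
There are $c,C>0$, depending only on $H$, such that for all $p,\delta>0$,
\[
\PP(g(0)>\delta)\le C\exp\big(-c(p\delta^\kappa)^{2H}\big).
\]
\end{lemma}

\begin{proof}
We may take $\delta=1$. Let $R=C_0/p$ and $v=w(\cdot/R)$, so that $\Lambda v+p\ge0$ by \eqref{eq:barrier}. If $h\le v$, then $g(0)=u(0)\le v(0)=1$. By self-similarity, the probability that $h\le v$ fails is at most $\PP(\|h\|>R^{-H})$. Now apply \eqref{eq:fernique}.
\end{proof}

The function $P_t\mu$ is the pressure seen at resolution $t$. The next lemma compares it with $p+\Lambda P_th$, its value in full contact.

\begin{lemma}\label{lmm:poisson}
For $t>0$ we have $P_t\mu=p+(\Lambda P_t)*u$, and
\begin{gather}
|P_t\mu-p-\Lambda P_th|\le\frac2tP_tg,\label{eq:Pmu}\\
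P_tg\le g+(h-P_th)+pt .\label{eq:Pg}
\end{gather}
Moreover $\E P_t\mu(0)=p$, so the stationary measure $\mu$ has intensity $p$.
\end{lemma}

\begin{proof}
Test $\mu=p+\Lambda u$ with $\chi(\cdot/R)P_t(x-\cdot)$, where $\chi$ is a radially decreasing smooth cutoff equal to one near the origin. Let $R\to\infty$, using monotone convergence on the left, and \eqref{eq:decay} with dominated convergence on the right. This proves the first identity, and \eqref{eq:Pmu} follows from \eqref{eq:kernels} and $g\ge0$. The identity also gives $\partial_tP_tu=p-P_t\mu\le p$. Hence $P_tu\le u+pt$, which is \eqref{eq:Pg}. Finally, $\E u(x)=\E g(0)$ is a finite constant by Lemma~\ref{lmm:tail}, and $\int\Lambda P_t=0$.
\end{proof}

\section{The distribution of the gap}\label{sec:law}

We first compute the law of the gap for $H=1/2$. We then treat all $H$ by a different method. The two subsections are independent of each other.

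\subsection{Brownian surface case}

\begin{theorem}\label{thm:exact}
Let $H=1/2$. For every $p>0$ and $x\in\R^2$, the equilibrium gap satisfies
\begin{gather}\label{eq:exact}
\PP(g(x)>\delta)=e^{-2p\delta},\qquad\delta\ge0 .
\end{gather}
For every regular law $b$, the variable $g_b(x)$ has density proportional to
\begin{gather}\label{eq:boltzmann}
\exp\Big(-2\int_0^yb(z)\,dz\Big).
\end{gather}
\end{theorem}

Let us explain first why this value of $H$ is special. Equation \eqref{eq:soft} is driven by the noise $\xi=\Lambda h$, whose covariance operator is $\pi\Lambda^{-1}$ when $H=1/2$. On the other hand,
\begin{gather}\label{eq:commutator}
x_j\Lambda-\Lambda x_j=\Lambda^{-1}\partial_j .
\end{gather}
So the derivative of the covariance is a commutator with the elastic operator. This commutator does not change when the random potential $b'(g)$ is added to $\Lambda$. As a result, correlations can be expressed through the linear response even though the equation is nonlinear.

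We now set up the proof. Let $\HH$ be the real Hilbert space with inner product
\[
\langle\varphi,\psi\rangle_{\HH}=\frac1{4\pi}\int\hat\varphi\,\overline{\hat\psi}\,\frac{dk}{|k|}
=\pi\int\varphi\,\Lambda^{-1}\psi\,dx=\frac12\iint\frac{\varphi(x)\psi(y)}{|x-y|}\,dx\,dy,
\]
obtained by completing the test functions. Let $\xi$ be an isonormal Gaussian process on $\HH$. By \eqref{eq:cov} we can realize the surface as $h(x)=\xi(\theta_x)$, where $\hat\theta_x(k)=(e^{-ik\cdot x}-1)/|k|$. Then $\xi(\varphi)=\int h\Lambda\varphi$ for test functions $\varphi$ and for $\varphi=P_t$. We write $D$ for the Malliavin derivative with respect to $\xi$, and recall the integration by parts formula $\E[F\xi(\varphi)]=\E\langle DF,\varphi\rangle_{\HH}$ for $F\in\mathbb D^{1,2}$ \cite[Chapter 1]{nualart06}.

The first auxiliary lemma is a form of Price's formula \cite{price58} for differentiating a Gaussian expectation with respect to a covariance.

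\begin{lemma}\label{lmm:price}
Let $U_s=e^{sL}$ be a strongly continuous orthogonal group on $\HH$. Let $F,\Phi\in\mathbb D^{1,2}$, and let $\Phi_s$ be obtained from $\Phi$ by replacing $\xi$ with $\xi\circ U_s$. Suppose that $D\Phi$ lies in the domain of $L$ almost surely and that $\E\|LD\Phi\|_{\HH}^2<\infty$. Then
\[
\frac{d}{ds}\E[F\Phi_s]\Big|_{s=0}=\E\langle DF,LD\Phi\rangle_{\HH}.
\]
\end{lemma}

\begin{proof}
Let $f_n$ and $\phi_n$ be the symmetric kernels in the Wiener chaos expansions of $F$ and $\Phi$. Then
\[
\E[F\Phi_s]=\sum_nn!\,\langle f_n,U_s^{\otimes n}\phi_n\rangle .
\]
Let $L_1$ denote $L$ acting on the first variable. The hypotheses say that $\sum n\,n!\|f_n\|^2$ and $\sum n\,n!\|L_1\phi_n\|^2$ are finite. By the symmetry of the kernels, the $n$th term above has derivative $n\,n!\langle f_n,U_s^{\otimes n}L_1\phi_n\rangle$. The series of derivatives converges uniformly in $s$ by the Cauchy--Schwarz inequality. Its value at $s=0$ is $\E\langle DF,LD\Phi\rangle_{\HH}$.
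\end{proof}

Fix a regular law $b$ and put $a=b'(g_b)$, so that $m\le a\le M$. The inverse of $\Lambda+a:H^1(\R^2)\to L^2(\R^2)$ is
\[
G=\sum_{n\ge0}R_M\big[(M-a)R_M\big]^n .
\]
The series defines a symmetric kernel. Since $\sum_n(M-m)^nR_M^{n+1}=R_m$, it satisfies
\begin{gather}\label{eq:green}
R_M(x-y)\le G(x,y)\le R_m(x-y).
\end{gather}
By \eqref{eq:kernels}, $R_m\in L^1\cap L^{4/3}$. Thus for $\varphi\in L^4$ or $\varphi\in L^\infty$, the function $G\varphi=R_M(\varphi+(M-a)G\varphi)$ is bounded and continuous. Also $\|G(x,\cdot)\|_{\HH}^2\le\|R_m\|_{\HH}^2=1/(2m)$.

\begin{lemma}\label{lmm:derivative}
We have $g_b(x)\in\mathbb D^{1,2}$ and $Dg_b(x)=-G(x,\cdot)$. For $\psi\in C_c^\infty$, we have $\int g_b\psi\in\mathbb D^{1,2}$ and $D\int g_b\psi=-G\psi$.
\end{lemma}

\begin{proof}
Both variables are Lipschitz functions of $h$, so (G3) applies. The real functions $\varphi$ with $\hat\varphi\in C_c^\infty(\R^2\setminus\{0\})$ are dense in $\HH$. The shift associated with such a $\varphi$ is $\eta(y)=\E[h(y)\xi(\varphi)]$, which equals $\pi\Lambda^{-2}\varphi$ up to a constant and is bounded. By Theorem~\ref{thm:exist}(b), the quotient $v_\e=(g_b[h+\e\eta]-g_b[h])/\e$ is bounded uniformly in $\e$. Since $b''$ is bounded,
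\[
(\Lambda+a)v_\e=-\pi\Lambda^{-1}\varphi+O(\e)
\]
in the supremum norm. A bounded continuous solution of $(\Lambda+a)v=0$ vanishes, by Lemma~\ref{lmm:max} applied to $\pm v$ minus any positive constant. Hence $v_\e\to-\pi G\Lambda^{-1}\varphi$ uniformly, and the value of this limit at $x$ is $-\langle G(x,\cdot),\varphi\rangle_{\HH}$.
\end{proof}

Fix $f\in C_c^1(\R)$ and put $F=f(g_b(0))$. We introduce two correlation functions and a response function:
\[
A(x)=\E[F\,g_b(x)],\qquad B(x)=\E[F\,b(g_b(x))],\qquad\rho(x)=\E[f'(g_b(0))\,G(0,x)].
\]
The norm $\|g_b\|$ is integrable and $g_b$ is stationary, so $A$ and $B$ are continuous and bounded. By \eqref{eq:green}, $\rho$ is integrable. The next identity plays the role of the supersymmetric Ward identity.

\begin{lemma}\label{lmm:ward}
For $j=1,2$ and $\psi\in C_c^\infty(\R^2)$,
\begin{gather}\label{eq:ward}
\int A\,\partial_j\psi\,dx=\pi\int x_j\,\rho\,\psi\,dx .
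\end{gather}
The identity remains true for smooth $\psi$ with $\psi=O(|x|^{-2})$ and $\nabla\psi=O(|x|^{-3})$.
\end{lemma}

\begin{proof}
Let $\Phi=\int g_b\psi$ and $v=G\psi$. By \eqref{eq:green} and \eqref{eq:kernels}, $|v|\le C(1+|x|)^{-3}$ with a deterministic constant. The same bound holds for $\Lambda v=\psi-av$. Hence $\|\partial_jv\|_{\HH}^2\le\pi\int v\Lambda v$ is bounded by a deterministic constant.

Apply Lemma~\ref{lmm:price} with $U_s\varphi=\varphi(\cdot-se_j)$, so that $L=-\partial_j$. Replacing $\xi$ with $\xi\circ U_s$ replaces $h$ with $h(\cdot+se_j)-h(se_j)$. Therefore $\E[F\Phi_s]=\int A(x)\psi(x-se_j)\,dx$. With Lemma~\ref{lmm:derivative} we obtain
\begin{gather}\label{eq:ward1}
\int A\,\partial_j\psi=\E\big[f'(g_b(0))\langle G(0,\cdot),\partial_jv\rangle_{\HH}\big]
=\pi\,\E\big[f'(g_b(0))\,(G\Lambda^{-1}\partial_jv)(0)\big].
\end{gather}
For the second equality, note that the Riesz transform $\Lambda^{-1}\partial_jv$ lies in $L^2\cap L^4$. One can thus replace $G(0,\cdot)$ by $P_\e G(0,\cdot)$, use Plancherel's theorem, and let $\e\to0$ in $\HH$ and in $L^{4/3}$.

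The functions $x_jv$ and $x_j\Lambda v$ are in $L^2$. The product rule for $\partial_{k_j}(|k|\hat v)$ then shows that $x_jv\in H^1$ and that \eqref{eq:commutator} holds when applied to $v$. Consequently
\[
(\Lambda+a)(x_jv)=x_j\psi-\Lambda^{-1}\partial_jv,\qquad\text{so}\qquad G\Lambda^{-1}\partial_jv=G(x_j\psi)-x_jv .
\]
Both sides of the last equation are continuous, so we may evaluate it at $x=0$, where $x_jv$ vanishes. Substitution into \eqref{eq:ward1} gives \eqref{eq:ward}.

For the last claim, apply \eqref{eq:ward} to $\chi(\cdot/R)\psi$ with a smooth cutoff $\chi$. The term in which the derivative falls on the cutoff is $O(1/R)$, and the other terms converge by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By stationarity we take $x=0$. Let
\[
N_t(x)=\Lambda^{-1}P_t(x)=\frac1{2\pi(t^2+|x|^2)^{1/2}} .
\]
This function satisfies
\begin{gather}\label{eq:Nt}
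\Lambda P_t=-\Delta N_t,\qquad N_t+x\cdot\nabla N_t=tP_t .
\end{gather}
Testing \eqref{eq:soft} with $P_t$, as in Lemma~\ref{lmm:poisson}, gives
\[
\int b(g_b)P_t=-\xi(P_t)+\int g_b\,\Delta N_t .
\]
Multiply by $F$ and take expectations. Integration by parts and Lemma~\ref{lmm:derivative} give $-\E[F\xi(P_t)]=\pi\int\rho N_t$. Lemma~\ref{lmm:ward} with $\psi=\partial_jN_t$, summed over $j$, gives $\int A\Delta N_t=\pi\int\rho\,x\cdot\nabla N_t$. By \eqref{eq:Nt} we arrive at
\begin{gather}\label{eq:main}
\int BP_t=\pi t\int\rho P_t=\pi\,\E\big[f'(g_b(0))\;t\,(GP_t)(0)\big].
\end{gather}

Now let $t\to0$. The left side tends to $B(0)$. For every $\lambda>0$,
\[
t\,(R_\lambda P_t)(0)=\int_0^\infty\frac{t\,e^{-\lambda s}}{2\pi(t+s)^2}\,ds\longrightarrow\frac1{2\pi}.
\]
By \eqref{eq:green}, the random factor $t(GP_t)(0)$ lies between two deterministic quantities with this limit. Hence
\[
\E\big[f(g_b(0))\,b(g_b(0))\big]=\frac12\,\E f'(g_b(0))\qquad\text{for all }f\in C_c^1(\R).
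\]
The law $\nu$ of $g_b(0)$ therefore solves $\nu'=-2b\nu$ in distributions. This means that $\exp(2\int_0^yb)\,\nu$ has zero derivative, which proves \eqref{eq:boltzmann}.

For the laws \eqref{eq:bn}, the density is proportional to
\[
\exp\Big(-2py-\frac{y^2}n-2n\int_y^\infty\beta\Big).
\]
These functions tend to $e^{-2py}1_{\{y\ge0\}}$. They are dominated by $\exp(-2py-2\int_y^\infty\beta)$, which is integrable because $\beta$ grows linearly at $-\infty$. Since $g_{b_n}(0)\to g(0)$ by Theorem~\ref{thm:exist}(c), we obtain \eqref{eq:exact}.
\end{proof}

Real and simulated surfaces have a finite bandwidth. For these the theorem gives a sharp bound and a limit law.

\begin{corollary}\label{cor:band}
Let $\tilde h$ be a centered Gaussian field with stationary increments and $\tilde h(0)=0$, given as in \eqref{eq:cov} by a spectral density at most $(4\pi)^{-1}|k|^{-3}$. Then
\[
\E\,g[\tilde h](0)\le\frac1{2p}.
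\]
Let $h_n$ have spectral density $(4\pi)^{-1}|k|^{-3}1_{\{q_n\le|k|\le q_n'\}}$, where $q_n\downarrow0$ and $q_n'\uparrow\infty$. Then the law of $g[h_n](0)$ converges to \eqref{eq:exact}, and its mean converges to $1/(2p)$.
\end{corollary}

\begin{proof}
Write the Brownian surface as $h=\tilde h+h'$ with independent centered Gaussian terms. Their increments have smaller variance than those of $h$, so both lie in $\X$ by the Sudakov--Fernique inequality and the argument of Section~\ref{sec:model}. Convexity and Jensen's inequality give $g[\tilde h](0)\le\E(g[h](0)\mid\tilde h)$, which proves the bound.

Adding independent bands one at a time, we can realize $h_n=\E(h\mid\mathcal F_n)$ for a filtration that generates $h$. By martingale convergence in $\X$, $h_n\to h$ almost surely, and so $g[h_n](0)\to g[h](0)$. This sequence is uniformly integrable because $0\le g[h_n](0)\le\E(g[h](0)\mid\mathcal F_n)$.
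\end{proof}

\subsection{The general case}

In this subsection $H\in(0,1)$ is arbitrary. The letters $c,C$ denote positive constants that depend only on $H$ and may change from line to line.

\begin{theorem}\label{thm:gap}
Let $p,\delta>0$ and $s=p\,\delta^{(1-H)/H}$.

\textup{(a)} The gap $g(0)$ has a density $\varrho$, and for $s\le1$,
\[
cs\le\PP(g(0)\le\delta)\le Cs,\qquad c\,p\,\delta^{(1-2H)/H}\le\varrho(\delta)\le C\,p\,\delta^{(1-2H)/H}.
\]

\textup{(b)} For $s\ge1$,
\[
c\exp(-Cs^{2H})\le\PP(g(0)>\delta)\le C\exp(-cs^{2H}).
\]
\end{theorem}

By Lemma~\ref{lmm:tail} and \eqref{eq:Pmu}, the stationary fields $P_r\mu$ have finite variance. Let $\Sigma$ be the spectral measure of the pressure, normalized so that $P_r\mu-p$ has spectral measure $e^{-2r|k|}\Sigma(dk)$, with total mass $\var(P_r\mu(0))$.

\begin{theorem}\label{thm:pressure}
Let $r_p=p^{-1/(1-H)}$. For $0<r\le r_p$,
\begin{gather}\label{eq:variance}
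c\,p\,r^{H-1}\le\var(P_r\mu(0))\le C\,p\,r^{H-1}.
\end{gather}
For $q\ge C/r_p$,
\begin{gather}\label{eq:spectrum}
c\,p\,q^{1-H}\le\Sigma(\{|k|\le q\})\le C\,p\,q^{1-H}.
\end{gather}
\end{theorem}

\begin{remark}
The density of the gap blows up at zero when $H>1/2$ and vanishes there when $H<1/2$. In full contact the variance in \eqref{eq:variance} would be of order $r^{2H-2}$, so partial contact halves the exponent.
\end{remark}

By scaling, both theorems concern unit lengths and small $p$. The idea is that the smoothed pressure $P_1\mu$ is of order one where the surfaces nearly touch and contributes little elsewhere. As its mean is $p$, near contact should have probability of order $p$. The difficulty is that this event is rare, and the surface might look atypical on it. We control this effect with Cameron--Martin shifts, one scale at a time.

We decompose the surface by means of the stationary Gaussian fields
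\[
Y_r=r^{2-H}\partial_r^2P_rh,\qquad r>0,
\]
whose variance does not depend on $r$, and we put
\[
\Theta(x)=\int_0^\infty\min(r,1)\,r^{H-2}\,|Y_r(x)|\,dr .
\]
Since $\partial_rP_rh(x)\to0$ as $r\to\infty$, we have $\Lambda P_th=\int_t^\infty r^{H-2}Y_r\,dr$. Also $h-P_th=\int_0^t\Lambda P_sh\,ds$. It follows that
\begin{gather}\label{eq:theta}
|\Lambda P_th|\le\Theta,\qquad|h-P_th|\le t\,\Theta\qquad(t\ge1).
\end{gather}
The semigroup property gives $Y_{2r}=2^{2-H}P_rY_r$, and so by Jensen's inequality
\begin{gather}\label{eq:jensen}
e^{|Y_{2r}|/4}\le P_r\,e^{|Y_r|}.
\end{gather}
By \eqref{eq:cov}, the shift associated with $Y_r(x)$ is
\[
\varphi_{r,x}(y)=\E[h(y)Y_r(x)]=c_H\,r^{2-H}\int(e^{ik\cdot y}-1)\,e^{-ik\cdot x}\,|k|^{-2H}e^{-r|k|}\,dk .
\]
This function is bounded. Together with (G1) we get, for a constant $C_1\ge1$ and all measurable $\Psi\ge0$,
\begin{gather}\label{eq:shift}
\|\varphi_{r,x}\|_\infty\le C_1r^H,\qquad\E\big[\Psi(h)\,e^{|Y_r(x)|}\big]\le C\sum_\pm\E\,\Psi(h\pm\varphi_{r,x}).
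\end{gather}

Let $Q=[-\frac12,\frac12]^2$. We denote the probability of near contact under the load $p$ by
\[
\omega(p)=\PP\big(\min_Qg\le1\big).
\]
For $\lambda\ge1$, the inclusion $Q\subset\lambda^{1/H}Q$ and \eqref{eq:scaling} give
\begin{gather}\label{eq:omega}
\PP\big(\min_Qg\le\lambda\big)\le\omega(p\lambda^\kappa).
\end{gather}

\begin{lemma}\label{lmm:key}
Let $p\le1$ and $J\ge1$. Suppose that $\omega(p)>0$ and that $\omega(q)/q\le J\omega(p)/p$ for all $q\ge p$. Then
\[
\PP(P_1\mu(0)\ge2)\ge c_J\,\omega(p),
\]
where $c_J>0$ depends only on $H$ and $J$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\{\min_Qg\le1\}$. We first show that $\Theta$ remains of order one on $\mathcal E$. Apply \eqref{eq:shift} with $\Psi=1_{\mathcal E}$. By \eqref{eq:supnorm}, \eqref{eq:omega} and the hypothesis, for all $x$ and $r$,
\[
\E\big(e^{|Y_r(x)|}\mid\mathcal E\big)\le\frac{C}{\omega(p)}\,\PP\big(\min_Qg\le1+2C_1r^H\big)\le CJ(1+2C_1r^H)^\kappa\le CJ(1+r).
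\]
Splitting at $|y|=2$ shows that $\int\sup_{x\in Q}P_r(x-y)\,dy\le C(1+r^{-2})$. Hence \eqref{eq:jensen} gives
\[
\E\Big(\exp\big(\tfrac14\sup_Q|Y_{2r}|\big)\,\Big|\,\mathcal E\Big)\le CJ(1+r)(1+r^{-2}).
\]
By Jensen's inequality, $\E(\sup_Q|Y_r|\mid\mathcal E)\le C(1+\log J+|\log r|)$. This bound is integrable against $\min(r,1)r^{H-2}dr$. Thus there is $K_0=K_0(H,J)$ such that the event
\[
\mathcal E'=\mathcal E\cap\{\sup_Q\Theta\le K_0\}
\]
has probability at least $\omega(p)/2$.

On $\mathcal E'$, pick $x\in Q$ with $g(x)\le1$. Then $P_1g(x)\le K_0+2$ by \eqref{eq:Pg} and \eqref{eq:theta}. Moreover $P_1g(0)\le CP_1g(x)$ because $g\ge0$. Put $Z=\Lambda P_1h(0)$. We conclude that for some $K=K(H,J)>0$,
\begin{gather}\label{eq:good}
P_1g(0)\le K\quad\text{and}\quad Z\le K\qquad\text{on }\mathcal E'.
\end{gather}

Next we raise $Z$ without opening the gap. Write $h=Z\varphi+h^\perp$ with $\varphi(y)=\E[h(y)Z]/\E Z^2$, so that $h^\perp$ is independent of $Z$. The function $\varphi$ is continuous and $|\varphi(y)|\le C|y|^H$, so $\varphi\in\X$. By \eqref{eq:cov}, the Fourier transform of $\Lambda\varphi$ is a positive multiple of
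\[
|k|^{-2H}e^{-|k|}=\frac1{\Gamma(2H)}\int_0^\infty s^{2H-1}e^{-(1+s)|k|}\,ds .
\]
Thus $\Lambda\varphi$ is a positive mixture of Poisson kernels. By \eqref{eq:mono}, $g[z\varphi+h^\perp]$ is nonincreasing in $z$.

The event $\mathcal F=\{P_1g[K\varphi+h^\perp](0)\le K\}$ is independent of $Z$. By \eqref{eq:good} and monotonicity, it contains $\mathcal E'$. On $\mathcal F\cap\{Z\ge2K+2\}$, monotonicity gives $P_1g(0)\le K$, and then \eqref{eq:Pmu} gives $P_1\mu(0)\ge Z-2K\ge2$. The lemma follows with $c_J=\frac12\PP(Z\ge2K+2)$.
\end{proof}

\begin{lemma}\label{lmm:upper}
For all $p>0$ we have $\omega(p)\le Cp$.
\end{lemma}

\begin{proof}
Fix $p_0>0$ and let $S=\sup_{q\ge p_0}\omega(q)/q$, which is finite. Suppose that $S>2$, and choose $p\ge p_0$ with $\omega(p)/p\ge S/2$. Then $p<1$, and Lemma~\ref{lmm:key} applies with $J=2$. Since $\E P_1\mu(0)=p$, Markov's inequality gives $c_2\,\omega(p)\le p/2$. Hence $S\le\max(2,1/c_2)$, whatever the value of $p_0$.
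\end{proof}

For the lower bound we look at the surface from a point that carries load. For a nonnegative field $V$ that is jointly stationary with $\mu$, put
\[
\langle V\rangle=\E\int_QV\,d\mu .
\]
Thus $\langle1\rangle=p$. The quantity $\E\int_{z+Q}\int_{z'+Q}P_t(x-y)V(y)\,dy\,\mu(dx)$ depends only on $z-z'$. Summing it over $z'\in\mathbb Z^2$ with $z=0$, and over $z\in\mathbb Z^2$ with $z'=0$, we obtain
\begin{gather}\label{eq:transport}
\langle P_tV\rangle=\E[V(0)\,P_t\mu(0)].
\end{gather}

\begin{lemma}\label{lmm:palm}
For all $p>0$ we have $\langle\Theta\rangle\le Cp$. For $p\le1$,
\begin{gather}\label{eq:moments}
\E[g(0)\,P_1\mu(0)]\le Cp,\qquad\E[(P_1\mu(0))^2]\le Cp .
\end{gather}
\end{lemma}

\begin{proof}
For the first claim it is enough to show that $\langle|Y_r|\rangle\le Cp$ for all $r$ and $p$. By \eqref{eq:scaling}, the ratio $\langle|Y_r|\rangle/p$ depends only on $pr^{1-H}$, so we may take $r=2$. Let $\mu^\pm$ be the pressures for the surfaces $h\pm\varphi_{1,0}$. From \eqref{eq:jensen}, \eqref{eq:transport} and \eqref{eq:shift},
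\begin{gather}\label{eq:palm1}
\tfrac14\langle|Y_2|\rangle\le\langle P_1e^{|Y_1|}\rangle=\E\big[e^{|Y_1(0)|}P_1\mu(0)\big]\le C\sum_\pm\E P_1\mu^\pm(0).
\end{gather}
By \eqref{eq:supnorm}, the measures $\mu^\pm$ are carried by the set $\{g\le2C_1\}$. By \eqref{eq:supnorm}, \eqref{eq:kernels} and Lemma~\ref{lmm:poisson}, $|P_1\mu^\pm-P_1\mu|\le2C_1$. As the kernel $P_1$ is bounded below on $Q$, for every $z$ we get
\[
\mu^\pm(z+Q)\le C\big(P_1\mu(z)+2C_1\big)\,1_{\{\min_{z+Q}g\le2C_1\}} .
\]
The expectation of the right side is at most $Cp$, by Lemma~\ref{lmm:poisson}, \eqref{eq:omega} and Lemma~\ref{lmm:upper}. Summing over $z\in\mathbb Z^2$ with the summable weights $\sup_{z+Q}P_1$ gives $\E P_1\mu^\pm(0)\le Cp$. With \eqref{eq:palm1}, this proves the first claim.

Now let $p\le1$. At $\mu$-almost every point we have $g=0$. At such a point \eqref{eq:Pg}, \eqref{eq:Pmu} and \eqref{eq:theta} give
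\[
P_1g\le\Theta+1,\qquad P_2\mu\le1+\Theta+P_2g\le3\Theta+3 .
\]
By \eqref{eq:transport}, the two expectations in \eqref{eq:moments} equal $\langle P_1g\rangle$ and $\langle P_2\mu\rangle$. Both are therefore at most $Cp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We begin with (b). The upper bound is Lemma~\ref{lmm:tail}. For the lower bound take $\delta=1$ and $p=s\ge1$. Inequality \eqref{eq:Pg} with $t=1/p$ gives $g(0)\ge P_th(0)-h(0)-1$. The variable $P_th(0)-h(0)$ is centered Gaussian with standard deviation $cp^{-H}$. It exceeds $2$ with probability at least $c\exp(-Cp^{2H})$.

We turn to (a). The bound $\PP(g(0)\le\delta)\le Cs$ follows from scaling and Lemma~\ref{lmm:upper}. For the converse let $p\le1$. By \eqref{eq:moments} there is $K=K(H)\ge1$ such that $\E[P_1\mu(0)1_{\{g(0)>K\}}]\le p/2$. The Cauchy--Schwarz inequality and \eqref{eq:moments} then give
\[
\frac{p^2}4\le\Big(\E\big[P_1\mu(0)1_{\{g(0)\le K\}}\big]\Big)^2\le Cp\;\PP(g(0)\le K).
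\]
The last probability depends only on $pK^\kappa$. Choosing $p=sK^{-\kappa}$ proves the lower bound for every $s\le1$.

For the density we may take $p=1$. Let $W(\delta)=\PP(g(0)\le\delta)$. We have shown that $c\delta^\kappa\le W(\delta)\le C\delta^\kappa$ on $(0,1]$, and $\log W$ is concave by (G2). Hence $W$ is absolutely continuous with density $\varrho=W\sigma$, where $\sigma$ is the right derivative of $\log W$. For $\delta\le1$, concavity gives
\[
\sigma(\delta)\le\frac2\delta\log\frac{W(\delta)}{W(\delta/2)}\le\frac C\delta .
\]
Choose $\lambda=\lambda(H)>1$ such that $W(\lambda\delta)\ge2W(\delta)$ whenever $\lambda\delta\le1$. For such $\delta$, concavity gives $\sigma(\delta)\ge(\log2)/(\lambda\delta)$. For $1/\lambda\le\delta\le1$ we have $\sigma(\delta)\ge\sigma(1)$, and $\sigma(1)>0$ because $W(1)<1$ by (b). Thus $c/\delta\le\sigma(\delta)\le C/\delta$ on $(0,1]$. Since $\kappa-1=(1-2H)/H$, the proof is complete.
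\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
By \eqref{eq:scaling}, $r^{1-H}P_r\mu(0)$ has the law that $P_1\mu(0)$ has under the load $pr^{1-H}$. It therefore suffices to prove \eqref{eq:variance} for $r=1$ and $p\le1$. The upper bound is in \eqref{eq:moments}. Theorem~\ref{thm:gap} gives $\omega(p)\ge cp$, and Lemma~\ref{lmm:upper} gives $\omega(q)\le Cq$ for all $q$. So Lemma~\ref{lmm:key} applies with $J$ depending only on $H$, and $\PP(P_1\mu(0)\ge2)\ge cp$. As $\E P_1\mu(0)=p\le1$, the variance is at least $cp$.

The upper bound in \eqref{eq:spectrum} follows from $\Sigma(\{|k|\le q\})\le e^2\var(P_{1/q}\mu(0))$. For the lower bound, let $r\le r_p$ and $K>0$. Then
\[
\var(P_r\mu(0))=\int e^{-2r|k|}\,\Sigma(dk)\le\Sigma(\{|k|\le K/r\})+e^{-K}\var(P_{r/2}\mu(0)).
\]
By \eqref{eq:variance}, the last term is at most half of the left side if $K=K(H)$ is large. Taking $r=K/q$ finishes the proof.
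\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:exist}}

\begin{proof}
All functions below are continuous and $O(w)$.

We start with (b), writing \eqref{eq:soft} as $\Lambda u+b(u-h)=0$. This equation has a comparison principle: if
\[
\Lambda v_1+b(v_1-h)\le0\le\Lambda v_2+b(v_2-h),
\]
then $v_1\le v_2$. Indeed, for any $\e>0$, Lemma~\ref{lmm:max} applies to $v_1-v_2-\e$ with $\eta=m\e$. This gives uniqueness. Comparison with $u\pm\|\varphi\|_\infty$ gives the bound in the supremum norm.

For existence we solve
\[
u=R_M\big(Mu-b(u-h)\big)
\]
in $\X$. By \eqref{eq:barrier} we have $P_tw\le w+C_0t$, so $MR_M(w+K)\le w+K+C_0/M$ for $K>0$. In the equivalent norm $\sup|f|/(w+K)$, the right side of the equation is therefore Lipschitz in $u$ with constant $(1-m/M)(1+C_0/(MK))$. This is less than one for large $K$. The right side is also Lipschitz in $h$, and (b) follows from the contraction principle.

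Next we prove the minimality in (a), which implies uniqueness. Put $\e=p/(2C_0)$. Choose $K$ so that $h$ is an interior point of the set
\[
\mathcal U=\{f\in\X:|f|\le\bar v\},\qquad\bar v=K+\e w .
\]
Note that $|\Lambda\bar v|\le p/2$. Let $g$ be an equilibrium gap with $u=g+h$, and let $v\ge h$ satisfy $\Lambda v+p\ge0$. For $0<\tau<1$ put $v_\tau=(1-\tau)v+\tau\bar v\ge h$. On $\{u>v_\tau\}$ we have $g>0$, hence $\Lambda u=-p$ and $\Lambda(u-v_\tau)\le-\tau p/2$. Lemma~\ref{lmm:max} gives $u\le v_\tau$, and letting $\tau\to0$ gives $u\le v$.

It remains to prove existence, continuity and (c). For $f\in\mathcal U$ let $u_n[f]=g_{b_n}[f]+f$. Choose $K'>0$ with $\beta(-K')\ge2p$. Then $b_n\ge p$ on $[0,\infty)$ and $b_n\le-p$ on $(-\infty,-K']$, so comparison gives
\begin{gather}\label{eq:apriori}
-\bar v-K'\le u_n[f]\le\bar v .
\end{gather}
Let $f,f'\in\mathcal U$ with $\|f-f'\|\le\tau\e$ and $\tau\le1$, and put
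\[
v=(1-\tau)u_n[f]+\tau\bar v+\tau\e w .
\]
Then $v-f'\ge(1-\tau)(u_n[f]-f)+\tau(\bar v-f)$. Since $b_n$ is increasing and concave,
\[
\Lambda v+b_n(v-f')\ge\tau\big(\Lambda\bar v+p+\e\Lambda w\big)\ge0 .
\]
Hence $u_n[f']\le v$. Using \eqref{eq:apriori} and exchanging $f$ and $f'$, we obtain
\begin{gather}\label{eq:lipschitz}
\|u_n[f]-u_n[f']\|\le C\|f-f'\|,
\end{gather}
with $C$ independent of $n$.

Apply \eqref{eq:lipschitz} to $h$ and its small translates. It shows that the functions $u_n[h]$ are locally equicontinuous, so a subsequence converges locally uniformly to some $u=O(w)$. Put $g=u-h$ and $g_n=g_{b_n}[h]$. Along the subsequence, \eqref{eq:apriori} and \eqref{eq:decay} give
\[
n\beta(g_n)=p+\frac{g_n}n+\Lambda u_n[h]\longrightarrow p+\Lambda u=:\mu
\]
in distributions. Thus $\mu\ge0$ and $\beta(g)=0$, that is, $g\ge0$. On a compact subset of $\{g>0\}$ we have $\beta(g_n)=0$ for large $n$, so $\mu(\{g>0\})=0$. The upper bound in \eqref{eq:apriori} holds for $h$ with any smaller $\e>0$ and a suitable $K$. Together with $u\ge h$, this shows that $u\in\X$.

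So $g$ is an equilibrium gap. By uniqueness the whole sequence converges, which is (c). Passing to the limit in \eqref{eq:lipschitz} gives the continuity of $h\mapsto g[h]$.
\end{proof}

\end{document}
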